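\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Que}[Thm]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\Ar}{Ar}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Kl}{Kl}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\nn}{\mathsf{n}}
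\newcommand{\aQl}{\overline{\mathbb{Q}}_\ell}

\title{Existence of $\ell$-adic sheaves with prescribed\\ wild ramification on curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a smooth projective curve over $\overline\F_p$, and quasi-unipotent $\ell$-adic representations of the inertia groups at finitely many of its points. We decide when these are, up to degeneration of Jordan blocks, the local monodromies of a lisse sheaf that is unramified elsewhere. The rank, the characteristic and the wild ramification are arbitrary. In positive genus the determinant is the only obstruction. On the projective line Fourier transforms lower the rank until a conductor inequality holds, and we show that then again the determinant is the only obstruction. For non-resonant data this solves the Deligne--Simpson problem in characteristic $p$.

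The sheaves come from a Poincar\'e series on $\GL_n$. We use the local Rankin--Selberg functional equation to show that the Kloosterman terms in its first Whittaker coefficient vanish.
\end{abstract}

\section{Introduction}

\subsection{Local monodromy of $\ell$-adic sheaves}

Fix distinct primes $p$ and $\ell$, a connected smooth projective curve $X$ of genus $g$ over $\overline\F_p$, and a finite non-empty set $S$ of points of $X$. A lisse $\aQl$-sheaf $V$ on $U=X\setminus S$ gives a representation $V_s$ of the inertia group $I_s$ for every $s\in S$. The Deligne--Simpson problem asks which collections $(V_s)$ occur for irreducible $V$. Its weak form drops irreducibility and allows Jordan blocks to degenerate.

The representations of $I_s$ that we prescribe are quasi-unipotent, as are all those that come from sheaves over a finite field. They have the form
\[ M=\bigoplus_\rho \rho\otimes\UU_{\lambda(\rho)},\]
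where $\rho$ runs through the irreducible representations with finite image, and $\UU_\lambda$ is the tame unipotent representation whose Jordan type is the partition $\lambda$. We write $M'\preceq M$ if for all $\rho$ the partitions $\lambda'(\rho)$ and $\lambda(\rho)$ have the same size and $\lambda'(\rho)\le\lambda(\rho)$ in the dominance order. If $M$ has finite image, then $M'\preceq M$ means $M'\cong M$.

A \emph{local datum} of rank $n$ is a collection $R=(R_s)_{s\in S}$ of such representations, all of dimension $n$. We take $R_x$ to be trivial for $x\notin S$. We call $R$ \emph{realizable} if there is a lisse sheaf $V$ on $U$ with $V_s\preceq R_s$ for all $s\in S$. A necessary condition is
\begin{center}
(det)\quad some rank one sheaf on $U$ has the local monodromies $\det R_s$.
\end{center}
By class field theory, (det) says that the prime-to-$p$ parts of the $\det R_s$, viewed as characters of $\prod_{\ell'\ne p}\Z_{\ell'}(1)$, have product $1$.

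\subsection{Known cases}

Over $\C$ the problem concerns matrices in given conjugacy classes with product $1$. After the work of Simpson \cite{Simpson}, the rigid case was solved by Katz \cite{KatzRLS} and the case of generic eigenvalues by Kostov \cite{Kostov}. For the weak form see \cite{CB}. The general case is settled by \cite{CBS} together with \cite{CBH} or \cite{Shu}. For connections with irregular singularities, the rigid case is due to Arinkin \cite{Arinkin}, and various other cases are treated in \cite{Hiroe,KLMNS,JY}.

Less is known in characteristic $p$. Katz's algorithm handles tame rigid data, and Arinkin's extension of it, found independently by Deligne, handles wild rigid data when $p$ is large compared with $n$. The counts of Drinfeld \cite{Drinfeld}, Deligne--Flicker \cite{DF} and Yu \cite{Yu} give existence for several kinds of tame data; Deligne \cite{Deligne} poses the counting problem for arbitrary local monodromy. Wild monodromy can be prescribed when it factors through $p$-groups \cite{Harbater}, for special data by the trace formula \cite{Gross}, or at the cost of tame ramification at auxiliary points \cite{KatzLG,GL}. We know of no earlier criterion for general non-rigid wild data.

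\subsection{Results}

Let $\Ar(M)=\dim M-\dim M^{I_s}+\Sw(M)$ be the Artin conductor. Put
\[ c(M)=\min_\rho\frac{\Ar(M\otimes\rho^\vee)}{\dim M\cdot\dim\rho},\qquad c(R)=\sum_{s\in S}c(R_s),\]
where $\rho$ runs through the irreducible constituents of $M$. This quantity governs Arinkin's algorithm. For tame data, $c(R)\ge2$ is Kostov's condition $(\omega_n)$. We say that $R$ is \emph{split over $\F_q$} if $X$ and the points of $S$ are defined over $\F_q$, and every irreducible constituent of every $R_s$ extends to the local Weil group. Each datum is split over some finite field.

\begin{Thm}\label{Thm-Existence}
Suppose that $c(R)\ge 2-2g$. Then $R$ is realizable if and only if it satisfies {\rm(det)}. In that case it is realized by a sheaf defined over any given finite field over which $R$ is split.
\end{Thm}

The hypothesis is automatic if $g\ge1$. The remaining case is the following.

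\begin{Thm}\label{Thm-Reduction}
Suppose that $g=0$, $n\ge2$ and $c(R)<2$. There is an explicit sequence of operations on $R$, made of rank one twists, a change of coordinate and at most two Fourier transforms, with the following property. Either one of the transforms is undefined, and $R$ is not realizable; or the result is a datum of rank less than $n$, which is realizable if and only if $R$ is.
\end{Thm}

In rank one realizability is (det), and a datum of rank zero is realizable. So the two theorems decide realizability for every local datum on every curve. In particular they determine which collections of representations with finite image are the local monodromies of a lisse sheaf.

We call $R$ \emph{non-resonant} if there is no datum $R'$ of rank $0<m<n$ that satisfies (det) and has $R'_s\subset R_s^{\rm ss}$ for all $s$. This is the analogue of Kostov's condition of generic eigenvalues. It holds, for instance, if one $R_s$ is irreducible.

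\begin{Thm}\label{Thm-Irreducible}
If $R$ is non-resonant, then there is an irreducible lisse sheaf $V$ on $U$ with $V_s\cong R_s$ for all $s\in S$ if and only if $R$ is realizable.
\end{Thm}

For resonant data we do not decide whether an irreducible solution exists.

The main work is the proof of Theorem \ref{Thm-Existence}. Poincar\'e series are a standard tool for globalization \cite{Henniart,GL}. Usually one shrinks the support at an auxiliary place until a single term survives. Here no such place is available, and we bound the support of the local Kloosterman integrals instead. Section \ref{Sec-Lemmas} contains two elementary lemmas, \S\ref{Sec-Local} proves the local bound, and \S\ref{Sec-Global} combines it with the product formula. Theorem \ref{Thm-Reduction} is proved in \S\ref{Sec-Line} along the lines of \cite{Arinkin}; an inequality of Bushnell and Henniart removes the restriction on $p$. In \S\ref{Sec-Remarks} we deduce Theorem \ref{Thm-Irreducible} and raise two questions.

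\section{Swan conductors and symmetric polynomials}\label{Sec-Lemmas}

\subsection{A comparison of Swan conductors}

\begin{Lem}\label{Lem-Path}
Let $M$ and $M'$ be representations of $I_s$ with finite image, of dimensions $n,m>0$, in which an irreducible $\rho$ has multiplicities $e_\rho$ and $f_\rho$. Suppose that the virtual character $\delta=\frac1n[M]-\frac1m[M']$ is non-zero. Then there is a $\rho$ with
\[ \frac{f_\rho}m<\frac{e_\rho}n\qquad\text{and}\qquad \frac{\Sw(M'\otimes\rho^\vee)}m\ge\frac{\Sw(M\otimes\rho^\vee)}n .\]
\end{Lem}

\begin{proof}
Let $\Gamma=\Gamma_0\supset\Gamma_1\supset\cdots$ be the lower ramification filtration of a finite quotient of $I_s$ through which $M$ and $M'$ factor. Let $j$ be maximal with $\delta|_{\Gamma_j}\ne0$. As $\delta$ has degree zero, some irreducible $\theta_j$ has a positive coefficient in $\delta|_{\Gamma_j}$. If $\theta_{i+1}$ has a positive coefficient in $\delta|_{\Gamma_{i+1}}$, then it occurs in the restriction of an irreducible $\theta_i$ that has a positive coefficient in $\delta|_{\Gamma_i}$. Descending in this way we reach $\rho=\theta_0$.

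By Clifford's theorem $\rho|_{\Gamma_i}$ is a sum of $\Gamma$-conjugates of $\theta_i$ for $i\le j$. Since $\delta$ is a class function on $\Gamma$, the inner product $(\delta,\rho)_{\Gamma_i}$ is positive for $i\le j$. It is zero for $i>j$. The case $i=0$ is the first inequality. The second follows from
\[ \Sw(\delta\otimes\rho^\vee)=-\sum_{i\ge1}\frac{|\Gamma_i|}{|\Gamma_0|}\,(\delta,\rho)_{\Gamma_i}\le0 .\qedhere\]
\end{proof}

\subsection{A test polynomial}

Let $\Lambda_e=\C[x_1^{\pm1},\dots,x_e^{\pm1}]^{S_e}$. For decreasing $\nu\in\Z^e$ let $P_\nu(x;t)$ be the Hall--Littlewood polynomial \cite[Ch.~III]{Macdonald}. The $P_\nu$ are related to the monomial symmetric functions by a matrix over $\Z[t]$ that is unitriangular for the dominance order, and $P_{\nu+(1^e)}=x_1\cdots x_eP_\nu$. Let $\langle \phi\rangle_t$ be the coefficient of $P_0=1$ in the expansion of $\phi$ in this basis. Then
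\begin{gather}
\langle P_\nu(x;t)P_{\nu'}(x^{-1};t)\rangle_t=0\quad\text{for }\nu\ne\nu',\label{Eq-Orth}\\
\prod_{\alpha=1}^e\prod_{\beta=1}^f\frac{1-tx_\alpha y_\beta}{1-x_\alpha y_\beta}=\sum_\kappa P_\kappa(x;t)Q_\kappa(y;t),\label{Eq-Cauchy}
\end{gather}
where $\kappa$ runs through the partitions with at most $\min(e,f)$ parts. The second formula is \cite[III (4.4)]{Macdonald}. The first is a polynomial identity in $t$. It holds when $t^{-1}$ is a prime power, because the $P_\nu$ are then proportional to the Satake transforms of the double cosets \cite[V (3.3)]{Macdonald}.

We shall use $t=q$, a prime power, and then omit $t$ from the notation. A \emph{string} of length $l$ is a sequence $y,qy,\dots,q^{l-1}y$ with $y\in\C^\times$.

\begin{Lem}\label{Lem-Test}
Let $\lambda$ be a partition of $e$ with $b$ parts. There is a $z\in\Lambda_e$, homogeneous of degree $0$, such that:
\begin{enumerate}
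\item $\langle z\rangle\ne0$.
\item If $z(x)\ne0$ and the multiset $x$ is a union of strings whose lengths form the partition $\lambda'$, then $\lambda'\le\lambda$.
\item Let $0\le f<e$, let $\kappa$ be a partition with at most $f$ parts, and let $j\in\Z$. If $\langle z\,(x_1\cdots x_e)^jP_\kappa(x^{-1})\rangle\ne0$, then $j\le bf/e$. If moreover $j=bf/e>0$, then all parts of $\lambda$ are equal.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $b=e_1\ge\dots\ge e_l$ be the conjugate partition. We use a shuffle product in the style of Feigin and Odesskii \cite{FO}:
\[ z_t=\sum_{\varphi}\ \prod_{\substack{\alpha\ne\beta\\ \varphi(\alpha)=\varphi(\beta)}}\Big(1-t\frac{x_\alpha}{x_\beta}\Big)\prod_{\varphi(\alpha)>\varphi(\beta)}\frac{1-tx_\alpha/x_\beta}{1-x_\alpha/x_\beta},\qquad z=z_q .\]
Here $\varphi$ runs through the maps $\{1,\dots,e\}\to\{1,\dots,l\}$ whose $i$-th fibre has $e_i$ elements. The product of $z_t$ with the Vandermonde determinant is an alternating Laurent polynomial over $\Z[t]$. Hence $z_t$ is a symmetric Laurent polynomial over $\Z[t]$, clearly of degree $0$.

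The polynomial $z_0$ stays bounded when any one variable tends to infinity, and so it is constant. In the limit $x_1\gg\dots\gg x_e$ only the increasing $\varphi$ contributes, and we find $z_0=1$. Thus $\langle z_t\rangle_t\in 1+t\Z[t]$, and $\langle z\rangle\equiv1\pmod q$. This proves part 1.

For part 2 we may move the strings slightly, so that the $x_\alpha$ are distinct and still $z(x)\ne0$. Take a $\varphi$ whose term is non-zero. Then $x_\beta=qx_\alpha$ forces $\varphi(\alpha)<\varphi(\beta)$. So each string meets each fibre of $\varphi$ at most once, and for all $k$
\[ \lambda'_1+\dots+\lambda'_k\le\sum_i\min(k,e_i)=\lambda_1+\dots+\lambda_k .\]

For part 3, multiply $x_1,\dots,x_f$ by $T$ and let $T\to\infty$. The term of $\varphi$ is $O(T^{\sum f_i(e_i-f_i)})$, where $f_i$ is the number of $\alpha\le f$ in the $i$-th fibre. Let $D$ be the maximum of these exponents. Every monomial $x^\nu$ of $z$ then has $\nu_1+\dots+\nu_f\le D$. By triangularity so does every $P_\nu$ that occurs in $z$. By (\ref{Eq-Orth}) the hypothesis implies that $P_\nu$ occurs for $\nu=\kappa-(j^e)$. This $\nu$ has sum $0$, and its last $e-f$ entries equal $-j$. Hence $(e-f)j\le D$. With $u=f/e$ and $u_i=f_i/e_i$, concavity gives
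\[ \sum_i f_i(e_i-f_i)=\sum_ie_i^2u_i(1-u_i)\le b\sum_ie_iu_i(1-u_i)\le b\,e\,u(1-u).\]
So $j\le bu$. If equality holds and $u>0$, then all $u_i$ equal $u$ and all $e_i$ equal $b$.
\end{proof}

\section{Local Kloosterman integrals}\label{Sec-Local}

We fix an isomorphism $\aQl\cong\C$. In this section $K$ is a local field of characteristic $p$, with integers $\cO$, uniformizer $\varpi$, valuation $v$ and $q$ residue classes. Let $\psi$ be a character of $K$ that is trivial on $\varpi^{-d}\cO$ and not on $\varpi^{-d-1}\cO$. Let $G=\GL_n(K)$, let $N=N_n$ be its upper unipotent subgroup, and put $\psi(u)=\psi(\sum u_{i,i+1})$ for $u\in N$. A \emph{Whittaker function} is a smooth function $W$ on $G$ with $W(ug)=\psi(u)W(g)$ for $u\in N$.

Let $M=\bigoplus_i\rho_i\otimes\UU_{\lambda_i}$ be an $n$-dimensional representation of the inertia group, with distinct $\rho_i$. We assume that each $\rho_i$ extends to the Weil group, and we fix a unitary extension. Put $r_i=\dim\rho_i$ and $e_i=|\lambda_i|$, and let $b_i$ be the number of parts of $\lambda_i$. Then
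\begin{equation}\label{Eq-Artin}
\Ar(M\otimes\rho_i^\vee)=r_in-b_i+\Sw(M\otimes\rho_i^\vee).
\end{equation}
We view $\det M$ as a character of $\cO^\times$.

\subsection{Plancherel measure}

For $x\in\C^\times$ let ${\rm un}(x)$ be the unramified character with value $x$ at $\varpi$. Under the local Langlands correspondence \cite{LRS}, the semisimple parameters $\bigoplus_i\bigoplus_{\alpha=1}^{e_i}\rho_i\otimes{\rm un}(x_{i,\alpha})$ form a Bernstein component $\Omega$ of $G$. As $\rho_i$ is irreducible on inertia, it has no non-trivial unramified self-twist. So the corresponding factor of the Bernstein centre is $\bigotimes_i\Lambda_{e_i}$. For the Plancherel measure $\mu$ on the tempered representations in $\Omega$ one has
\begin{equation}\label{Eq-Planch}
\int\big(\textstyle\bigotimes_i\phi_i\big)(\pi)\,d\mu(\pi)=C\prod_i\langle \phi_i\rangle\qquad(\phi_i\in\Lambda_{e_i}),
\end{equation}
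with a constant $C>0$.

Indeed, $\mu$ is proportional to the product of the Plancherel measures of the Iwahori components of the groups $\GL_{e_i}(K)$; see \cite{BHK} and \cite[Thms.~5.7 and 6.12]{AP}. A tempered representation in an Iwahori component is induced from twisted Steinberg representations, so it contains the sign character of the finite Hecke algebra exactly once. Hence $\int \phi\,d\mu$ is proportional to the value at $1$ of the product of $\phi$ with the sign idempotent. By Macdonald's formula, which holds in the generic affine Hecke algebra \cite{Lusztig}, the product of $P_\nu(x;q^{-1})$ with the spherical idempotent vanishes at $1$ for $\nu\ne0$. The involution $T_w\mapsto(-q)^{-l(w)}T_w$, $q^{1/2}\mapsto-q^{-1/2}$ fixes the Bernstein elements and exchanges the two idempotents. So $\int P_\nu(x;q)\,d\mu=0$ for $\nu\ne0$, which is (\ref{Eq-Planch}).

From now on $z=\bigotimes_iz_i$, where $z_i$ is attached to $\lambda_i$ by Lemma \ref{Lem-Test}. We regard $z$ as an element of the Bernstein centre of $G$ that is zero outside $\Omega$.

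\subsection{Howe vectors}

The following construction is due to Howe and Rodier; see \cite{Rodier,Baruch}. For $L>|d|$ let $\Delta=\diag(\varpi^{(2L+d)i})_{1\le i\le n}$ and
\[ J_L=\Delta\,\big(1+\varpi^L{\rm M}_n(\cO)\big)\,\Delta^{-1}.\]
The formula $\theta(j)=\psi(\sum j_{i,i+1})$ defines a character of $J_L$. We have $J_L=N^LB^L$, where $N^L=N\cap J_L$ and $B^L$ is the lower triangular part of $J_L$. The character $\theta$ is $\psi$ on $N^L$ and is trivial on $B^L$. As $L$ grows, the groups $N^L$ exhaust $N$ and the groups $B^L$ shrink to $1$. Let $H\subset G$ be the group of matrices with last row $\eta=(0,\dots,0,1)$.

\begin{Lem}\label{Lem-Howe}
\begin{enumerate}
\item A function on $G$ that is left and right $(J_L,\theta)$-equivariant vanishes on $N$ outside $N^L$.
\item A Whittaker function that is right $(J_L,\theta)$-equivariant vanishes on $H$ outside $N(H\cap J_L)$.
\end{enumerate}
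\end{Lem}

\begin{proof}
After conjugating by $\Delta$ we may assume that $J_L=1+\mathfrak k$ with $\mathfrak k=\varpi^L{\rm M}_n(\cO)$, and that $\mathfrak k$ is its own annihilator for the pairing $\psi(\tr AY)$. Both $\theta$ and $\psi$ are given by $1+Y\mapsto\psi(\tr EY)$, where $E$ has entries $1$ just below the diagonal and $0$ elsewhere.

Suppose that the function in part 1 is non-zero at $u\in N$. Then $E-u^{-1}Eu$ annihilates $\mathfrak k\cap u^{-1}\mathfrak ku$, and so $uA=A'u$ for some $A,A'\in E+\mathfrak k$. The first basis vector $\epsilon$ is fixed by $u$, whence $uA^i\epsilon=A'^i\epsilon$. The matrix with columns $\epsilon,A\epsilon,\dots,A^{n-1}\epsilon$ lies in $J_L$, and so does the one for $A'$. Hence $u\in J_L$.

Suppose that the function in part 2 is non-zero at $g\in H$. In the same way $gA=A'g$, with $A\in E+\mathfrak k$ and $A'-E$ upper triangular. So $\eta A^i=\eta A'^ig$. The matrix with rows $\eta A^{n-1},\dots,\eta A,\eta$ lies in $H\cap J_L$, and the one for $A'$ lies in $N$. Hence $g\in N(H\cap J_L)$.
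\end{proof}

Let $\pi$ be irreducible and generic. A function in its Whittaker model is determined by its restriction to $H$. So by part 2 the space $\pi^{J_L,\theta}$ has dimension at most one, and its non-zero elements do not vanish at $1$. For large $L$ it is non-zero: take $W$ with $W(1)=1$, take $L$ so large that $B^L$ fixes $W$, and average over $N^L$ against $\psi^{-1}$.

The tempered $\pi$ in $\Omega$ are generic. They form finitely many families of induced representations, and in each family the restriction to a compact subgroup is constant. We can therefore fix $L$ such that $\dim\pi^{J_{L'},\theta}=1$ for all these $\pi$ and all $L'\ge L$. Let $B_\pi$ be the Whittaker function in $\pi^{J_L,\theta}$ with $B_\pi(1)=1$. By Lemma \ref{Lem-Howe}, the restriction $B_\pi|_H$ does not depend on $\pi$.

\begin{Lem}\label{Lem-Packet}
The function
\[ W(g)=\int z(\pi)B_\pi(g)\,d\mu(\pi)\]
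has compact support modulo $N$. It equals $z\cdot W^0$ for a Whittaker function $W^0$ supported on $NJ_L$, where $G$ acts by right translation.
\end{Lem}

\begin{proof}
Let $\phi^0$ be equal to $\theta/\vol(J_L)$ on $J_L$ and to $0$ elsewhere, and let $\phi=z\cdot\phi^0\in C_c^\infty(G)$. Let $\xi_\pi\in\pi^{J_L,\theta}$ be a unit vector. The Plancherel formula \cite{Waldspurger} gives
\[ \phi(g)=\int z(\pi)\,(\pi(g)\xi_\pi,\xi_\pi)\,d\mu(\pi).\]
It suffices to show that $\int_N\phi(ug)\psi(u)^{-1}du=\vol(N^L)W(g)$.

Fix $g$. Choose $L'\ge L$ so large that this integral may be taken over $N^{L'}$, and that $B^{L'}$ fixes $\xi_\pi$ and $\pi(g)\xi_\pi$ for all $\pi$. On vectors fixed by $B^{L'}$, averaging over $N^{L'}$ against $\psi^{-1}$ projects to the line $\pi^{J_{L'},\theta}$ and preserves the Whittaker functional. So it factors through that functional, and
\[ \int_{N^{L'}}(\pi(ug)\xi_\pi,\xi_\pi)\psi(u)^{-1}du=B_\pi(g)\int_{N^{L'}}(\pi(u)\xi_\pi,\xi_\pi)\psi(u)^{-1}du .\]
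The last integral is $\vol(N^L)$ by part 1 of Lemma \ref{Lem-Howe}. In particular $B_\pi(g)$ is continuous and bounded in $\pi$. Integration against $z\,d\mu$ completes the proof.
\end{proof}

\subsection{The support of the Kloosterman integrals}

Let $0<m<n$. For $h\in\GL_m(K)$, an $m\times(n-m)$ matrix $Y$ and $a\in K^\times$ put
\begin{gather*}
w(h)=\begin{pmatrix}0&1_{n-m}\\h&0\end{pmatrix},\qquad u(Y)=\begin{pmatrix}1_m&Y\\0&1_{n-m}\end{pmatrix},\\
\Kl(a,h)=\int W\big(a\,w(h)u(Y)\big)\,\psi(Y_{m,1})^{-1}\,dY .
\end{gather*}
On the support of $W$ the determinant is bounded above and below, and the maximal minors of the last $m$ rows are bounded. These rows are $ah(1_m,Y)$. So for fixed $a$ the integrand vanishes unless $Y$ lies in a compact set and $h$ lies in a compact set modulo $N_m$.

\begin{Prop}\label{Prop-Support}
Let $W$ be as in Lemma \ref{Lem-Packet}, let $a\in K^\times$ and put $k=-v(a)$.
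\begin{enumerate}
\item $W(1)\ne0$. One has $W(a1_n)=0$ if $k\ne0$, and $W(a1_n)=\det M(a)\,W(1)$ if $k=0$.
\item If $\Kl(a,\cdot)$ is not identically zero on $\GL_m(K)$, then $k\ge m(c(M)+d)$.
\item If equality holds in part 2, then $M$ has a direct summand $M_1$ with $M_1^{\oplus n}\cong M^{\oplus m}$, and $\Kl(a,\varepsilon h)=\det M_1(\varepsilon)\Kl(a,h)$ for all $\varepsilon\in\cO^\times$.
\end{enumerate}
\end{Prop}

\begin{proof}
For $\pi$ in $\Omega$, the central character $\omega_\pi$ is $\det M$ on $\cO^\times$, and
\begin{equation}\label{Eq-Central}
\omega_\pi(a)=C(a)\prod_{i,\alpha}x_{i,\alpha}^{-r_ik}
\end{equation}
with $C(a)$ independent of $\pi$. The functional $\langle\cdot\rangle$ kills homogeneous polynomials of non-zero degree. So part 1 follows from (\ref{Eq-Planch}) and part 1 of Lemma \ref{Lem-Test}.

Write $Y=(y,Y')$, where $y$ is the first column. For fixed $y$ put
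\[ \Phi(h)=\int W\big(a\,w(h)u(y,Y')\big)\,dY' .\]
It is enough to prove parts 2 and 3 for each such $\Phi$ in place of $\Kl(a,\cdot)$. The function $\Phi$ is a Whittaker function on $\GL_m(K)$ with compact support modulo $N_m$. Such a function vanishes if it pairs to zero with the $\psi^{-1}$-Whittaker model of every irreducible generic representation \cite[\S3]{JPS1}.

Let $\tau$ be irreducible and generic, and let $W'$ lie in its $\psi^{-1}$-Whittaker model. We express the pairing of $\Phi$ with $W'$ by gamma factors, as one does in the theory of Bessel functions; cf.\ \cite{Chai}. Apply the functional equation \cite[Thm.~2.7]{JPS2} to the right translate of $B_\pi$ by $u(y,0)$. Written out in terms of $B_\pi$ and $W'$ themselves, it reads
\begin{multline}\label{Eq-FE}
\int_{N_m\backslash\GL_m(K)}\int B_\pi\big(w(h)u(y,Y')\big)W'(h)|\det h|^{s-1+\frac{n-m}2}\,dY'dh\\
=\omega_\tau(-1)^{n-1}\gamma(s,\pi\times\tau,\psi)\,Z,
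\end{multline}
where
\[ Z=\int_{N_m\backslash\GL_m(K)}B_\pi\big(\diag(h,1_{n-m})u(y,0)\big)W'(h)|\det h|^{s-\frac{n-m}2}dh .\]
By Lemma \ref{Lem-Howe}, $Z$ depends neither on $\pi$ nor on $s$. The left side of (\ref{Eq-FE}) converges for ${\rm Re}\,s\ll0$, and is a Laurent series in $q^s$. Each coefficient is an integral over a compact set that depends only on an open subgroup fixing the Whittaker function. So we may integrate coefficient by coefficient against $z(\pi)\omega_\pi(a)d\mu(\pi)$. It follows that $\Phi$ pairs to zero with $W'$ unless the Laurent series
\begin{equation}\label{Eq-Average}
\int z(\pi)\,\omega_\pi(a)\,\gamma(s,\pi\times\tau,\psi)\,d\mu(\pi)
\end{equation}
is non-zero. Suppose that it is non-zero.

Let $M'$ be the restriction to inertia of the semisimple parameter of $\tau^\vee$. Let $f_i$ be the multiplicity of $\rho_i$ in $M'$, and put
\[ A_i=r_im(1+d)+\Sw(M'\otimes\rho_i^\vee),\qquad T=q^{-s}.\]
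The gamma factor is that of the tensor product of the two semisimple parameters. For an unramified character $\chi$ and $\zeta=\chi(\varpi)T$ one has
\[ \frac{L(1-s,\chi^{-1})}{L(s,\chi)}=-\zeta\,\frac{1-\zeta^{-1}}{1-q^{-1}\zeta^{-1}} .\]
Together with the formula for unramified twists of epsilon factors, this gives
\[ \gamma(s,\pi\times\tau,\psi)=C_\tau\prod_i\prod_{\alpha=1}^{e_i}\Big((Tx_{i,\alpha})^{A_i}\prod_{\beta=1}^{f_i}\frac{1-q\,y_{i,\beta}/(Tx_{i,\alpha})}{1-y_{i,\beta}/(Tx_{i,\alpha})}\Big),\]
with $C_\tau$ and the $y_{i,\beta}$ independent of $\pi$. Expand this in $T^{-1}$ by (\ref{Eq-Cauchy}) and insert it in (\ref{Eq-Average}). By (\ref{Eq-Planch}) and (\ref{Eq-Central}) there is for every $i$ a partition $\kappa$ with at most $f_i$ parts such that
\[ \big\langle z_i\,(x_{i,1}\cdots x_{i,e_i})^{A_i-r_ik}P_\kappa(x_i^{-1})\big\rangle\ne0 .\]
Part 3 of Lemma \ref{Lem-Test} now yields
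\begin{equation}\label{Eq-Key}
r_ik\ge A_i-b_if_i/e_i\qquad\text{for every $i$ with }f_i<e_i .
\end{equation}

Suppose first that $\frac1m[M']\ne\frac1n[M]$. Choose $i$ by applying Lemma \ref{Lem-Path} to $M^{\rm ss}$ and $M'$. Then $f_i/e_i<m/n<1$, and (\ref{Eq-Key}) and (\ref{Eq-Artin}) give
\[ r_ik>r_imd+\frac mn\Ar(M\otimes\rho_i^\vee)\ge r_im\,(d+c(M)).\]
Suppose next that $\frac1m[M']=\frac1n[M]$. Then $f_i/e_i=m/n$ for all $i$, and the same inequalities hold for all $i$ with $\ge$ in place of $>$. This proves part 2.

If $k=m(c(M)+d)$, then only the second case can occur, and (\ref{Eq-Key}) is an equality for all $i$. Hence $b_im/n$ is an integer, and by Lemma \ref{Lem-Test} the $b_i$ parts of $\lambda_i$ are equal. Taking $b_im/n$ of these parts for each $i$ defines $M_1$. Every $\tau$ that pairs non-trivially with $\Phi$ has $\omega_\tau^{-1}=\det M_1$ on $\cO^\times$. So $h\mapsto\Phi(\varepsilon h)-\det M_1(\varepsilon)\Phi(h)$ pairs to zero with every $\tau$, and it vanishes.
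\end{proof}

At almost all places we use a simpler function.

\begin{Lem}\label{Lem-Unram}
Suppose that $d=0$ and that $M$ is trivial. Then the assertions of Proposition \ref{Prop-Support} hold for the right $\GL_n(\cO)$-invariant Whittaker function $W$ with support $N\GL_n(\cO)$ and $W(1)=1$.
\end{Lem}

\begin{proof}
Part 1 is clear. If $a\,w(h)u(Y)\in N\GL_n(\cO)$, then $a^n\det h$ is a unit and the maximal minors of $ah(1_m,Y)$ are integral. In particular $a^m\det h$ is integral, and so $k\ge0$. If $k=0$, then $Y$ is integral. In this case $\Kl(a,h)$ is a constant multiple of $W(a\,w(h))$, which is invariant under $h\mapsto\varepsilon h$.
\end{proof}

\section{Poincar\'e series}\label{Sec-Global}

\begin{proof}[Proof of Theorem \ref{Thm-Existence}]
Let $R$ be split over $\F_q$, satisfy (det) and have $c(R)\ge2-2g$. We argue by induction on $n$. Suppose that $R=R'\oplus R''$, where $R'$ has rank $0<m<n$ and $R'^{\oplus n}\cong R^{\oplus m}$. Then $c(R')=c(R'')=c(R)$. If $R'$ satisfies (det), then so does $R''$, and we conclude by induction. So we may assume that
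\begin{equation}\label{Eq-Assume}
\text{no such summand $R'$ satisfies (det).}
\end{equation}

Let $F$ be the function field of $X$ over $\F_q$, let $\A$ be its ring of adeles, and write $G=\GL_n$. For a split datum, (det) means that the product of the local determinants is trivial on $\F_q^\times$. Choose a non-trivial character $\psi$ of $\A/F$. Its local exponents satisfy $\sum_vd_v\deg v=2g-2$. Let $\Sigma$ consist of $S$ and the places with $d_v\ne0$. For $v\in\Sigma$ let $z_v$ and $W_v=z_v\cdot W_v^0$ be attached to $R_v$ by Lemma \ref{Lem-Packet}. For $v\notin\Sigma$ let $W_v$ be as in Lemma \ref{Lem-Unram}. The product $W=\prod_vW_v$ has compact support modulo $N(F)$. Hence
\[ \cP(g)=\sum_{\gamma\in N(F)\backslash G(F)}W(\gamma g)\]
is a smooth, compactly supported function on $G(F)\backslash G(\A)$.

We claim that $\cP\ne0$. Put $N_\gamma=N\cap\gamma^{-1}N\gamma$. By the Bruhat decomposition,
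\begin{equation}\label{Eq-Kuznetsov}
\int_{N(F)\backslash N(\A)}\cP(u)\psi(u)^{-1}du=\sum_\gamma\int_{N_\gamma(F)\backslash N(\A)}W(\gamma u)\psi(u)^{-1}du ,
\end{equation}
where $\gamma$ runs through the monomial matrices and only finitely many terms are non-zero. The term of $\gamma$ vanishes unless $\psi(\gamma u\gamma^{-1})=\psi(u)$ on $N_\gamma(\A)$. As is well known, this forces $\gamma$ to be block anti-diagonal with scalar blocks. So either $\gamma$ is scalar, or it is uniquely of the form $a\,w(h)$, where $0<m<n$, $a\in F^\times$, and $h\in\GL_m(F)$ is again block anti-diagonal with scalar blocks.

In the second case $N_\gamma=N_h\times N_{n-m}$ with $N_h=N_m\cap h^{-1}N_mh$. If we give all compact unipotent quotients volume $1$, the term is
\[ I(a,h)=\int_{N_h(\A)\backslash N_m(\A)}\prod_v\Kl_v(a,hu_v)\,\psi(u)^{-1}du .\]
Suppose that $I(a,h)\ne0$. The product formula, Proposition \ref{Prop-Support} and Lemma \ref{Lem-Unram} give
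\[ 0=-\sum_vv(a)\deg v\ \ge\ m\sum_v\big(c(R_v)+d_v\big)\deg v=m\big(c(R)+2g-2\big)\ge0 .\]
So equality holds at every place. By part 3 of the proposition, $R$ has a summand $R'$ as above, and $I(a,\varepsilon h')=\chi(\varepsilon)I(a,h')$ for all $h'$ and all $\varepsilon\in\F_q^\times$, where $\chi=\prod_s\det R'_s$. By (\ref{Eq-Assume}) the character $\chi$ is non-trivial. Hence $\sum_{h'}I(a,h')=0$.

Only the scalar terms remain. By part 1 of the proposition and (det), they add up to $(q-1)W(1)\ne0$. So (\ref{Eq-Kuznetsov}) is non-zero, which proves the claim.

Now $\cP$ is a non-zero vector in $L^2(G(F)\backslash G(\A))$. It is fixed by $G(\cO_v)$ for $v\notin\Sigma$. It is obtained by applying $\prod_{v\in\Sigma}z_v$ to another such vector, namely the Poincar\'e series formed with the $W_v^0$. Hence in the spectral decomposition \cite[Ch.~VI]{MW} there is an irreducible $\Pi$ that is unramified outside $\Sigma$ and has $z_v(\Pi_v)\ne0$ for all $v\in\Sigma$. This $\Pi$ is a subquotient of the representation induced from a cuspidal automorphic representation $\Pi_1\otimes\dots\otimes\Pi_r$ of a Levi subgroup.

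By Lafforgue's theorem \cite[Thm.~VI.9 and Cor.~VII.5]{Lafforgue}, each $\Pi_j$ corresponds to a Weil sheaf $V_j$ that is lisse outside $\Sigma$, compatibly with the local correspondence at all places. Let $V=\bigoplus_jV_j$ and let $v\in\Sigma$. The semisimple parameter of $V$ at $v$ is that of $\Pi_v$, so it is a point $x$ of $\Omega$ with $z_v(x)\ne0$. If $V_v=\bigoplus_i\rho_i\otimes\UU_{\lambda'_i}$, then $(x_{i,\alpha})_\alpha$ is a union of strings whose lengths form $\lambda_i'$. Part 2 of Lemma \ref{Lem-Test} gives $V_v\preceq R_v$. In particular $V$ is unramified on $\Sigma\setminus S$. Finally we twist each $V_j$ by a character of the degree so that its determinant has finite order. This does not change the local monodromy, and it makes $V$ a lisse sheaf on $U$ over $\F_q$.
\end{proof}

\section{The projective line}\label{Sec-Line}

In this section $X=\mathbb P^1$, and $S$ is allowed to vary. Realizability is unchanged by a change of coordinate, and by a twist with a rank one sheaf whose local monodromies have finite order. Such a sheaf exists with any prescribed local monodromies, provided that one of them is prescribed only up to a tame character.

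\subsection{Fourier transform of local data}

A \emph{tuple} $D=((\Phi_x)_{x\in\mathbb A^1},\Psi)$ consists of quasi-unipotent representations $\Phi_x$ of $I_x$, almost all zero, and $\Psi$ of $I_\infty$. Its rank is $\dim\Psi$. For a perverse sheaf $\cK$ on $\mathbb A^1$, let $D(\cK)$ consist of its vanishing cycles at the finite points and its nearby cycles at $\infty$. We call $D$ \emph{realizable} if $D(\cK)\preceq D$ for some $\cK$.

We recall Laumon's principle of stationary phase; see \cite[\S\S2.3--2.4]{Laumon} and \cite[Ch.~7]{KatzESDE}. Let $\cL_y$ be the Artin--Schreier sheaf of the function $t\mapsto yt$. One has uniquely $\Psi=\Psi^{>1}\oplus\bigoplus_y\Psi^y\otimes\cL_{-y}$, where $\Psi^{>1}$ has slopes $>1$ and the $\Psi^y$ have slopes $<1$. Define a tuple $\hat D$ by
\[ \hat\Phi_y=\cF^{(\infty,0)}(\Psi^y),\qquad \hat\Psi=\cF^{(\infty,\infty)}(\Psi^{>1})\oplus\bigoplus_x\cF^{(0,\infty)}(\Phi_x)\otimes\cL_x .\]
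Then the Fourier transform of $\cK$ has the tuple $\widehat{D(\cK)}$. The functors $\cF^{(0,\infty)}$ and $\cF^{(\infty,0)}$ are equivalences between all representations and those with slopes $<1$. They take tame characters to tame characters. The functor $\cF^{(\infty,\infty)}$ is a self-equivalence of the representations with slopes $>1$. The rank of $\hat D$ is
\begin{equation}\label{Eq-Rank}
\sum_x\big(\dim\Phi_x+\Sw\Phi_x\big)+\sum_\sigma\max(\sigma-1,0),
\end{equation}
where $\sigma$ runs through the slopes of $\Psi$ with multiplicity.

The local transforms are defined over $\F_p$, so they preserve quasi-unipotence by Grothendieck's monodromy theorem. Being equivalences, they take $\rho\otimes\UU_\lambda$ to $\hat\rho\otimes\UU_\lambda$. Thus $D'\preceq D$ if and only if $\hat D'\preceq\hat D$. The Fourier transform is a self-equivalence of the perverse sheaves on $\mathbb A^1$. Therefore $D$ is realizable if and only if $\hat D$ is.

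To pass between tuples and data, write $M=M^{\rm u}\oplus M^{\rm nu}$ for the decomposition into the unipotent part and its complement. Let $\nn$ be the logarithm of the monodromy. We call a tuple $D$ of rank $n$ \emph{admissible} if $\dim\Phi_x^{\rm nu}\le n$ for all $x$. In this case we define a datum $R(D)$ by $R(D)_\infty=\Psi$ and $R(D)_x=\Phi_x^{\rm nu}\oplus Q_x$. Here $Q_x$ is the largest unipotent representation, for $\preceq$, of dimension $n-\dim\Phi_x^{\rm nu}$ such that
\begin{equation}\label{Eq-Ranks}
\rk(\nn^j\mid Q_x)\le\rk(\nn^{j-1}\mid\Phi_x^{\rm u})\qquad\text{for all }j\ge1 .
\end{equation}
A largest one exists. The functions $j\mapsto\rk\nn^j$ are exactly the convex functions $\mathbb N\to\mathbb N$ that are eventually zero, and this class is closed under maxima.

\begin{Lem}\label{Lem-Tuples}
A tuple $D$ is realizable if and only if it is admissible and $R(D)$ is realizable.
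\end{Lem}

\begin{proof}
Suppose that $D(\cK)\preceq D$. Then $\cK=V[1]$ for a lisse sheaf $V$ on the open set where $\Phi_x=0$. At each finite point the nearby and vanishing cycles have the same non-unipotent part, so $D$ is admissible. On the unipotent part of $V_x$ one has $\nn^j={\rm var}\circ\nn^{j-1}\circ{\rm can}$. So $V_x^{\rm u}$ satisfies (\ref{Eq-Ranks}), and $V$ realizes $R(D)$.

Conversely let $V$ realize $R(D)$. The middle extension of $V[1]$ has vanishing cycles $V_x/V_x^{I_x}$. On their unipotent part the rank of $\nn^{j-1}$ is $\rk(\nn^j\mid V_x^{\rm u})$, which is at most $\rk(\nn^{j-1}\mid\Phi_x^{\rm u})$. Add skyscraper sheaves until the dimensions agree with those of the $\Phi_x$. The result $\cK$ has $D(\cK)\preceq D$.
\end{proof}

For a datum $R$ put $D(R)=((R_x/R_x^{I_x})_x,R_\infty)$. Then $R(D(R))=R$. We say that the \emph{Fourier transform} of $R$ is \emph{defined} if $\widehat{D(R)}$ is admissible, and we then put $\hat R=R\big(\widehat{D(R)}\big)$. We obtain:

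\begin{Cor}\label{Cor-Fourier}
A datum $R$ is realizable if and only if $\hat R$ is defined and realizable.
\end{Cor}

\subsection{Lowering the rank}

We call an irreducible $\rho$ \emph{minimal} if no twist of it by a character has smaller slope. If $\rho$ is minimal of slope $\sigma$ and $\rho'$ is irreducible of slope $\sigma'$, then by \cite[Thm.~AS]{BH}
\begin{equation}\label{Eq-BH}
\Sw(\rho'\otimes\rho^\vee)\ge\tfrac12\dim\rho\cdot\dim\rho'\cdot\max(\sigma,\sigma').
\end{equation}
We also use that $\Ar(\End\rho)$ is even, since $\End\rho$ is orthogonal with trivial determinant \cite{Serre}.

\begin{Lem}\label{Lem-Slopes}
Let $M$ have dimension $n$ and $c(M)<2$. Suppose that the minimum defining $c(M)$ is attained at a minimal $\rho$ of dimension $r>1$. Then
\[ n\,c(M)\ge\sum_{\sigma'}\max(\sigma',1),\]
where $\sigma'$ runs through the slopes of $M$ with multiplicity. In particular $c(M)\ge1$.
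\end{Lem}

\begin{proof}
Let $\sigma$ be the slope of $\rho$. For irreducible $\rho'$ of slope $\sigma'$ put $\delta(\rho')=\Ar(\rho'\otimes\rho^\vee)/(r\dim\rho')$. Semisimplification does not increase the Artin conductor. So $n\,c(M)\ge\sum\dim\rho'\cdot\delta(\rho')$, where the sum is over the constituents of $M$ with multiplicity. By (\ref{Eq-BH}),
\[ \delta(\rho')\ge1+\frac\sigma2\quad\text{for }\rho'\not\cong\rho,\qquad\qquad\delta(\rho)\ge1+\frac\sigma2-\frac1{r^2}.\]
If $\sigma\ge2$, then the even integer $r^2\delta(\rho)$ is at least $2r^2-1$. So all $\delta(\rho')$ are at least $2$, contrary to $c(M)<2$. Hence $\sigma<2$.

As $r>1$, the representation $\rho$ is wild. Since $r\sigma$ is an integer, we get
\[ 2/r^2\le1/r\le\sigma\le2-1/r\le2-2/r^2 .\]
This gives $1+\sigma/2-1/r^2\ge\max(\sigma,1)$. So $\delta(\rho')\ge\max(\sigma',1)$ whenever $\sigma'=\sigma$. If $\sigma'\ne\sigma$, the same bound holds because $\delta(\rho')=1+\max(\sigma,\sigma')$.
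\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm-Reduction}]
For $s\in S$ let $\rho_s$ attain the minimum in $c(R_s)$. The numbers $c(R_s)$ are invariant under twists. By Corollary \ref{Cor-Fourier} it suffices to find operations that lower the rank whenever they are defined.

Suppose first that all $\rho_s$ are characters. Choose the coordinate so that $\infty\notin S$. Twist by a rank one sheaf that has local monodromy $\rho_s^{-1}$ at each $s\in S$, is tame at $\infty$ and is unramified elsewhere. Now $R_\infty$ is a sum of $n$ copies of a tame character, and
\[ n':=\sum_{x\in\mathbb A^1}\Ar(R_x)=n\,c(R)<2n .\]
The tuple $\widehat{D(R)}$ has rank $n'$ and slopes $\le1$ at $\infty$. It has $\hat\Phi_y=0$ for $y\ne0$, and $\hat\Phi_0=\chi^{\oplus n}$ for a tame character $\chi$. Assume that $\hat R$ is defined. If $\chi\ne1$, then $\hat R_0=\chi^{\oplus n}\oplus1^{\oplus(n'-n)}$. If $\chi=1$, then $\hat R_0$ is unipotent with $\nn^2=0$. Twist by the Kummer sheaf with local monodromy $\chi^{-1}$ at $0$. The Artin conductor at $0$ becomes $n'-n$ in the first case, and it is at most $n'/2$ in the second. Both numbers are less than $n$. By (\ref{Eq-Rank}), a second Fourier transform has rank less than $n$.

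Suppose next that some $\rho_s$ has dimension greater than $1$. Lemma \ref{Lem-Slopes}, applied after a twist, shows that $c(R_s)\ge1$ at every such point. So there is only one, and we place it at $\infty$. Twist so that $\rho_s$ becomes trivial for all finite $s$ and $\rho_\infty$ becomes minimal. This is possible because minimality is not affected by tame twists. By (\ref{Eq-Rank}) and Lemma \ref{Lem-Slopes}, the Fourier transform has rank at most
\[ n\sum_{s\ne\infty}c(R_s)+n\big(c(R_\infty)-1\big)=n\big(c(R)-1\big)<n .\qedhere\]
\end{proof}

\section{Complements and questions}\label{Sec-Remarks}

\subsection{Irreducible solutions}

\begin{proof}[Proof of Theorem \ref{Thm-Irreducible}]
Let $V$ realize a non-resonant datum $R$. The determinant of a non-zero proper subsheaf would contradict non-resonance, so $V$ is irreducible. If all $R_s$ have finite image, we are done. In general we deform $V$ to obtain the prescribed Jordan blocks.

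Write $V$ as a representation $\varrho\colon\pi_1(U)\to\GL_n(\cO_E)$, for a sufficiently large finite extension $E$ of $\mathbb Q_\ell$. Since $U$ is affine, the groups $\pi_1(U)$ and $I_s$ have $\ell$-cohomological dimension at most $1$. Their cohomology with finite $\ell$-torsion coefficients is finite. So the framed deformation rings of the reductions of $\varrho$ and $\varrho|_{I_s}$ are power series rings over $\cO_E$, and the lifts to $\cO_E$ form $\ell$-adic manifolds. The determinant is a submersion on them, because $\ad=\ad^0\oplus E$. Hence the lifts with determinant $\det\varrho$ form manifolds $\mathcal D$ and $\mathcal D_s$. Their tangent spaces at $\varrho$ are the spaces of cocycles with values in $\ad^0$.

The cokernel of $H^1(U,\ad^0)\to\bigoplus_sH^1(I_s,\ad^0)$ embeds in $H^2_c(U,\ad^0)$, which vanishes since $V$ is irreducible. Let $\mathcal G\subset\GL_n(\cO_E)$ be the principal congruence subgroup. It follows that the map
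\[ \mathcal D\times\mathcal G^S\to\prod_s\mathcal D_s,\qquad(\varrho',(g_s))\mapsto\big(g_s\,\varrho'|_{I_s}\,g_s^{-1}\big)_s,\]
is a submersion at $(\varrho,1)$, and so it is open there. By the closure relations between nilpotent orbits, $V_s\preceq R_s$ implies that $\varrho|_{I_s}$ is a limit of points of $\mathcal D_s$ that are isomorphic to $R_s$. So there are $\varrho'$ arbitrarily close to $\varrho$ with local monodromies $R_s$. These are absolutely irreducible once they are close enough.
\end{proof}

\subsection{Irreducible local monodromy}

If $R_s$ is irreducible, then $c(R_s)=\Ar(\End R_s)/n^2$. This gives a criterion that involves no algorithm.

\begin{Cor}
Let $X=\mathbb P^1$, and let $R$ be a datum that satisfies {\rm(det)} and has all $R_s$, $s\in S$, irreducible. Put ${\rm rig}(R)=2n^2-\sum_s\Ar(\End R_s)$, and suppose that ${\rm rig}(R)\ne2$. Then $R$ is the local monodromy of a lisse sheaf on $U$ if and only if ${\rm rig}(R)\le0$.
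\end{Cor}

\begin{proof}
If ${\rm rig}(R)\le0$, then $c(R)\ge2$ and Theorem \ref{Thm-Existence} applies. Conversely, a sheaf $V$ that realizes $R$ is irreducible. So the even number ${\rm rig}(R)=\chi(\mathbb P^1,j_*\End V)$ is at most $2$.
\end{proof}

For example, let $\rho$ be an irreducible representation of $I_\infty$ of dimension $n$, with finite image and with determinant of $p$-power order. If $\Sw(\End\rho)>n^2$, then $\rho$ extends to a representation of $\pi_1(\mathbb A^1_{\overline\F_p})$.

\subsection{Two questions}

For resonant data the sheaf given by Theorem \ref{Thm-Existence} may be reducible. In the tame case over $\C$, the existence of an irreducible solution is decided by comparing dimensions with those of all decompositions of the datum \cite{CBS,CBH,Shu}.

\begin{Que}
Does the analogous criterion decide the existence of an irreducible solution for resonant wild data in characteristic $p$?
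\end{Que}

In the presence of Jordan blocks, the deformation used for Theorem \ref{Thm-Irreducible} takes no account of Frobenius.

\begin{Que}
Let $R$ be non-resonant and split over $\F_q$, and suppose that it satisfies {\rm(det)} and $c(R)\ge2-2g$. For which $q$ is there a sheaf over $\F_q$ with $V_s\cong R_s$ for all $s$, Jordan blocks included?
\end{Que}

\end{document}
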